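\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\AR}{\mathbb A_{\mathbb R}}
\newcommand{\M}{\mathsf M}
\newcommand{\E}{\mathbb E}

\title{The Regularized PPT Relative Entropy of Entanglement Is Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularized relative entropy of entanglement with respect to states with positive partial transpose (PPT). This is the optimal error exponent for testing many copies of a given state against all PPT states. Its definition involves a limit over the number of copies. The known algorithms for such limits need a multiplicativity property that the PPT set lacks, and so they apply only to relaxations such as the Rains bound. We prove that the limit converges at a polynomial rate. There is an absolute constant $C$ such that, for every bipartite state of total dimension $d$, the value at $n\ge (d/\eps)^C$ copies is within $\eps$ of the limit. Hence the limit is computable, and it is approximated to accuracy $\eps$ by one convex program of size $(d/\eps)^{O(d^2)}$. We also obtain a single-copy variational formula. The proof replaces a PPT state on arbitrarily many copies by a plurisubharmonic function on single-copy matrices, and then rebuilds from that function an exactly PPT state on few copies. The results hold for a general class of free sets defined by tensorized positivity constraints, including multipartite PPT states and states with nonnegative Wigner function.
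\end{abstract}

\tableofcontents

\section{Introduction}

Consider a state $\rho$ of a finite-dimensional bipartite system $AB$, and let $\F_n$ be the set of states of $A^nB^n$ whose partial transpose on $B^n$ is positive semidefinite. The PPT relative entropy of $n$ copies, and its regularization, are
\begin{equation}\label{eq:def}
E_n(\rho)=\min_{\sigma\in\F_n}D(\rho^{\otimes n}\|\sigma),\qquad
E^\infty(\rho)=\lim_{n\to\infty}\frac{E_n(\rho)}n=\inf_{n}\frac{E_n(\rho)}n,
\end{equation}
where $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$. The quantity $E^\infty$ is an upper bound on distillable entanglement \cite{Rains99} and a lower bound on entanglement cost \cite{VP,HHT}. It is also the Stein exponent of testing $\rho^{\otimes n}$ against $\F_n$ \cite{BP,HY,LamiStein}. Each $E_n$ is the value of a convex program, but there are two obstacles to evaluating the limit:
\begin{enumerate}
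\item The sequence $E_n$ is not additive \cite{VW,Aud01}, so one copy does not suffice.
\item Every term $E_n/n$ is an \emph{upper} bound on $E^\infty$. Subadditivity gives no way to tell when such a bound is close to the limit.
\end{enumerate}
The limit was found for Werner states in 2001 \cite{Aud01}. To our knowledge, it has remained open whether any algorithm approximates it for general states.

The strongest general result is due to Fang, Fawzi and Fawzi \cite{FFF}. They approximate regularized relative entropies when the support function $X\mapsto\max_{\sigma\in\F_n}\Tr\sigma X$ is submultiplicative on positive operators. This covers the Rains set, which relaxes the PPT set, but it does not cover the PPT set itself. For instance, let $P$ be the antisymmetric projector on $\C^q\otimes\C^q$, with $q\ge3$. Every PPT state has $\Tr\sigma P\le 1/2$. On two copies, however, the product of maximally entangled states on $A_1A_2$ and on $B_1B_2$ gives $P\otimes P$ the expectation $(1-1/q)/2>1/4$.

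We take a different route. Given a PPT state on $N$ copies, with $N$ arbitrarily large, we construct a PPT state on $n$ copies that is almost as good per copy, with $n$ independent of $N$. A partial trace does not achieve this, because it can destroy the correlations that make the large state useful. We instead view the state as a polynomial of degree $N$ and keep only the $N$-th root of its modulus. We then show that this function retains enough information to enforce both positivity constraints at degree $n$.

\subsection{Main contributions}

\begin{enumerate}
\item {\bf A polynomial rate of convergence.} We prove that $E_n(\rho)/n\le E^\infty(\rho)+\eps$ for all $n\ge(d/\eps)^C$, where $d=\dim AB$ and $C$ is an absolute constant (Theorem~\ref{thm:main}). There is no assumption on the rank or symmetry of $\rho$.

\item {\bf Computability.} As a consequence, $E^\infty(\rho)$ can be computed to any prescribed accuracy. In fixed dimension, a convex program of size polynomial in $1/\eps$ suffices (Corollary~\ref{cor:alg}).

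\item {\bf A single-copy formula.} We express $E^\infty(\rho)$ through an extremal problem over two plurisubharmonic functions on $d\times d$ matrices (Theorem~\ref{thm:main}).

\item {\bf Other free sets.} The results hold in the general setting described next. This includes PPT constraints across several cuts and nonnegativity of the discrete Wigner function (Section~\ref{sec:use}).
\end{enumerate}

\subsection{Problem setting}\label{sec:setting}

Write $\M_d$ for the complex $d\times d$ matrices, with $d\ge2$, and $|A|$ for the Hilbert--Schmidt norm. Let $\omega=I/d$. We are given linear maps $\Phi_j:\M_d\to\M_{d_j}$ for $j=1,\dots,J$, with $\Phi_1$ the identity, and a number $K\ge2$. We assume that each $\Phi_j$ preserves traces and adjoints, and that
\begin{equation}\label{eq:K}
\Phi_j(\omega)=\omega_j:=I/d_j,\qquad d_j\le K,\qquad K^{-1}|A|\le|\Phi_j(A)|\le K|A|\quad\text{for all }A .
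\end{equation}
The \emph{free states} on $n$ copies are
\[
\F_n=\bigl\{\sigma\in\M_d^{\otimes n}:\ \Tr\sigma=1,\ \ \Phi_j^{\otimes n}(\sigma)\succeq0\text{ for all }j\bigr\}.
\]
These sets are convex, compact, permutation invariant and closed under tensor products, and they contain $\omega^{\otimes n}$. We define $E_n$ and $E^\infty$ by \eqref{eq:def}. The PPT problem is the case in which $J=2$, $\Phi_2$ is the partial transpose, and $K=d$.

\subsection{Related work}

The relative entropy of entanglement was studied by Vedral and Plenio \cite{VP}, and its PPT version by Rains \cite{Rains99,Rains01}. The regularized PPT quantity was evaluated for Werner states in \cite{Aud01} and for orthogonally invariant states in \cite{Aud02}. Its meaning in hypothesis testing comes from the generalized quantum Stein's lemma, which was formulated by Brand\~ao and Plenio \cite{BP} and proved by Hayashi and Yamasaki \cite{HY} and by Lami \cite{LamiStein}.

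Several other regularized quantities are known to be computable. Examples are the regularized Rains bound \cite{FFF} and certain channel divergences \cite{FF,XF}. Lami, Mele and Regula \cite{LMR} compute the zero-error PPT entanglement cost, for which Mele, Sen and Lami \cite{MSL} later gave a single-letter formula. Lami \cite{LamiPPT} gives a regularized formula for the PPT distillable entanglement. These works concern quantities different from \eqref{eq:def}. The reduction of permutation-invariant convex programs to polynomial size is standard; see \cite{FF,FFF,BergP}.

Our tools come from complex analysis. Bergweiler and Eremenko \cite{BE} characterized the logarithmic limits of one-variable polynomials with positive coefficients by the inequality $u(z)\le u(|z|)$. Our notion of a free profile is a matrix version of their condition, imposed for several cones at once. Subharmonic envelopes also appear in recent work on linear programming bounds \cite{Salmon}. Catlin and D'Angelo \cite{CD} showed that a strict Cauchy--Schwarz inequality, together with a curvature condition, makes high powers of a Hermitian polynomial positive definite. Lemma~\ref{lem:pos} is a quantitative statement of this type, and its proof adapts the local reproducing-kernel method of \cite{CD,BBS}. Approximation near a totally real set by means of the $\bar\partial$-equation goes back to H\"ormander and Wermer \cite{HW}, and Proposition~\ref{prop:peak} is a peak-section construction in the style of Tian \cite{Tian}. Beyond textbook facts, the only result that our proofs use without proof is H\"ormander's $L^2$ estimate, stated in Appendix~\ref{app:tools}.

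\subsection{Notations}

Logarithms are natural, $S(\rho)=-\Tr\rho\log\rho$, and $k=d^2-1$. We abbreviate plurisubharmonic to psh. The inner product of matrices is $\langle A,B\rangle=\Tr A^\dagger B$, and $\mu$ is the uniform probability measure on the unit sphere of the relevant matrix space.

We write $\Sym^n(\M_d)$ for the permutation-invariant elements of $\M_d^{\otimes n}$. For $X,\Xi\in\M_d^{\otimes n}$, let
\[
p_X(A)=d^n\Tr\bigl[XA^{\otimes n}\bigr],\qquad g_\Xi(a)=\langle\Xi,a^{\otimes n}\rangle .
\]
Each of these correspondences is a bijection from $\Sym^n(\M_d)$ onto the homogeneous polynomials of degree $n$ on $\M_d$. Finally, let $\Psi_j=(d_j/d)\,\Phi_j^*$, where $\Phi_j^*$ is the adjoint map. Then
\begin{equation}\label{eq:dual}
p_X(\omega)=\Tr X,\qquad p_X(\Psi_j(B))=d_j^{\,n}\Tr\bigl[\Phi_j^{\otimes n}(X)B^{\otimes n}\bigr].
\end{equation}

\section{Main results}

\subsection{A single-copy problem}

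Suppose that $\sigma\in\F_N$. By \eqref{eq:dual} and the Cauchy--Schwarz inequality, the function $u=N^{-1}\log|p_\sigma|$ satisfies
\begin{equation}\label{eq:CS}
2u\bigl(\Psi_j(ab^\dagger)\bigr)\le u\bigl(\Psi_j(aa^\dagger)\bigr)+u\bigl(\Psi_j(bb^\dagger)\bigr)
\end{equation}
for every $j$ and all matrices $a,b$ of the same size with $d_j$ rows. The number of copies does not appear in this inequality. We take it as a definition, and add a normalization relative to the reference function
\[
u_0(A)=\tfrac12\log\bigl(|\Tr A|^2+\eta^2|A-(\Tr A)\omega|^2\bigr),\qquad \eta=\frac{d}{K^2\sqrt k}\in[K^{-2},1].
\]

\begin{definition}[Free profile]
A \emph{free profile} is a smooth psh function $u$ on $\M_d\setminus\{0\}$, extended by $u(0)=-\infty$, that satisfies \eqref{eq:CS} and
\[
u(\zeta A)=u(A)+\log|\zeta|\ \ (\zeta\in\C),\qquad u(A^\dagger)=u(A),\qquad u(\omega)=0,\qquad |u-u_0|\le4\log K .
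\]
\end{definition}

The second object describes a vector close to the purification $\sqrt\rho^{\,\otimes N}$, on the same logarithmic scale.

\begin{definition}[Peak function]
Let $\tau>0$. A \emph{$\tau$-peak function} for $\rho$ is a psh function $V:\M_d\to[-\infty,\infty)$ such that $e^V$ is continuous and
\[
V(\zeta a)=V(a)+\log|\zeta|\ \ (\zeta\in\C),\qquad V(a)\le\log|a|,\qquad V(\sqrt\rho)\ge-\tau .
\]
\end{definition}

Taking the infimum over free profiles $u$ and $\tau$-peak functions $V$, we define
\[
G_\tau(\rho)=\log d-S(\rho)+\inf_{u,V}\ \sup_{|a|=1}\bigl\{2V(a)-u(aa^\dagger)\bigr\}.
\]
This quantity is nonincreasing in $\tau$ and involves only functions of $d\times d$ matrices.

\subsubsection{Overview}
The rest of this section compares $G_\tau$ with $E_n$ in both directions.
\begin{enumerate}
\item A free state on any number of copies yields a profile and a peak function. Hence $G_\tau\le E^\infty$.
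\item A profile yields a free state on polynomially many copies. This is the main step.
\item A peak function yields a vector close to $\sqrt\rho^{\,\otimes n}$.
\item Combining the last two steps bounds $E_n/n$ in terms of $G_{1/n}$.
\end{enumerate}
All proofs are in the Appendix.

\subsection{From many copies to one copy}

\begin{proposition}[Single-copy lower bound]\label{prop:lower}
For every state $\rho$ and every $\tau>0$, we have $G_\tau(\rho)\le E^\infty(\rho)$.
\end{proposition}

The profile is a smoothed version of $N^{-1}\log|p_\sigma|$. The peak function comes from projecting the purification of $\rho^{\otimes N\ell}$ onto the typical eigenspaces of $\sigma^{\otimes\ell}$.

\subsection{From one copy to polynomially many copies}

\subsubsection{Realizing a profile by a free state}

\begin{proposition}[Realization of profiles]\label{prop:real}
There is an absolute constant $C_1$ with the following property. Let $0<\eps\le1/10$, let $u$ be a free profile, and let $n\ge(K/\eps)^{C_1}$. Then there are a positive definite $\sigma_n\in\F_n$ and a function $h$ on the states of $\M_d$ such that $h$ is $(K/\eps)^{C_1}$-Lipschitz, $h\ge u-20\eps\log K$, and
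\begin{equation}\label{eq:inv}
\langle\Xi,\sigma_n^{-1}\Xi\rangle\le d^ne^{2\eps n}\int|g_\Xi(a)|^2e^{-nh(aa^\dagger)}\,d\mu(a)
\qquad\text{for all }\Xi\in\Sym^n(\M_d).
\end{equation}
\end{proposition}

The difficulty is that a profile records only a modulus, whereas positivity of an operator depends on phases. The phases are recovered as follows. Adding random noise preserves \eqref{eq:CS} for all $j$ simultaneously, and it makes the profile smooth along the Hermitian matrices. There we approximate it by an entire function $\psi$. Plurisubharmonicity forces the profile to dominate $\re\psi$ slightly away from the Hermitian matrices. This allows us to correct $e^{n\psi}$ to a polynomial $f$ of degree $n$, with an exponentially small error. Each kernel $f(\Psi_j(ab^\dagger))$ is then nearly Gaussian near the diagonal and exponentially small elsewhere, and we show that such a kernel is positive definite. All the cones lie in the same space of Hermitian matrices, so one polynomial satisfies all the constraints.

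\subsubsection{Realizing a peak function by a vector}

For $s>0$, let $V_s(a)=\max_R V(Ra)$. The maximum is over the unitary operators $R$ on the Hilbert space $\M_d$ with $\|R-\mathrm{id}\|\le s$.

\begin{proposition}[Realization of peak functions]\label{prop:peak}
There is an absolute constant $C_2$ with the following property. Let $0<s\le1/10$ and $n\ge(K/s)^{C_2}$, and let $V$ be a $(1/n)$-peak function for $\rho$. Then there is $\Xi\in\Sym^n(\M_d)$ with
\[
\bigl|\Xi-\sqrt\rho^{\,\otimes n}\bigr|\le s,\qquad \int|g_\Xi(a)|^2e^{-2nV_s(a)}\,d\mu(a)\le20 .
\]
\end{proposition}

\subsection{Convergence rate and computability}

We now state the main result.

\begin{theorem}[Polynomial convergence and a single-copy formula]\label{thm:main}
There is an absolute constant $C$ such that the following holds in the setting of Section~\ref{sec:setting}. For every state $\rho$, every $\eps\in(0,1)$ and every $n\ge(K/\eps)^C$,
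\[
G_{1/n}(\rho)\ \le\ E^\infty(\rho)\ \le\ \frac{E_n(\rho)}{n}\ \le\ G_{1/n}(\rho)+\eps .
\]
In particular, $E_n(\rho)/n-\eps\le E^\infty(\rho)\le E_n(\rho)/n$, and $E^\infty(\rho)=\lim_{\tau\downarrow0}G_\tau(\rho)$.
\end{theorem}

Equivalently, the error at $n$ copies is at most $Kn^{-1/C}$ once $n>K^C$. The bound does not depend on $\rho$ or on the number $J$ of constraints.

\begin{corollary}[Computability]\label{cor:alg}
There is an algorithm that, given $K$, a rational $\eps\in(0,1)$, and $\rho,\Phi_1,\dots,\Phi_J$ with computable entries, returns $E^\infty(\rho)$ with error at most $\eps$. Moreover, $E^\infty(\rho)$ is within $\eps$ of the value of a relative entropy minimization with semidefinite constraints, of total size $J\,(K/\eps)^{O(K^2)}$.
\end{corollary}

\subsection{Use cases---entanglement and magic}\label{sec:use}

\paragraph{Bipartite entanglement.} Take $\Phi_2$ to be the partial transpose and $K=d$. Corollary~\ref{cor:alg} computes the regularized PPT relative entropy of every state. By the generalized quantum Stein's lemma \cite{HY,LamiStein}, this is the best exponential decay rate of the probability of accepting a PPT state, among tests that reject $\rho^{\otimes n}$ with probability at most a fixed $\alpha\in(0,1)$. It is also a computable lower bound on the entanglement cost. It is at least as large as the regularized relative entropy to any relaxation of the PPT set, including the Rains set.

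\paragraph{Multipartite entanglement.} Take $\Phi_2,\dots,\Phi_J$ to be the partial transposes across any collection of cuts. Again $K=d$.

\paragraph{Magic.} For odd $d$, let $W_x$, $x\in\mathbb Z_d^2$, be the phase-point operators \cite{Gross}. They are Hermitian and satisfy $\Tr W_x=1$, $\Tr W_xW_{x'}=d\,\delta_{xx'}$ and $\sum_xW_x=dI$. Let $\Phi_2(A)$ be the diagonal matrix with entries $d^{-1}\Tr AW_x$. Then \eqref{eq:K} holds with $K=d^2$, and $\F_n$ is the set of states with nonnegative Wigner function \cite{Veitch}. Thus the regularized relative entropy to this set is computable as well.

\section{Discussion}

We have shown that the regularized relative entropy converges at a polynomial rate for free sets defined as in Section~\ref{sec:setting}, and in particular for PPT states. The argument does not need a multiplicative support function.

The result has limitations. We have not optimized the exponent $C$, and the resulting program is far too large for numerical use. We do not know whether the true error is of order $(\log n)/n$ in fixed dimension, as it is at worst under the assumptions of \cite{FFF}. We also do not know whether the problem can be solved in time polynomial in $d$. Finally, the proof uses the explicit description of $\F_n$ by positivity constraints, and it does not apply to the set of separable states.

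\appendix
\section*{Appendix}

{\bf Additional notation.} A quantity is \emph{polynomial} if it is at most $(K/\eps)^c$ for an absolute constant $c$. ``For large $n$'' means for all $n$ exceeding some polynomial quantity. The symbol $O(\cdot)$ hides only absolute constants.

Let $\A=\{z\in\M_d:\Tr z=1\}$, and let $\AR$ be its Hermitian part. We write $z=x+iy$, where $x\in\AR$ and $y=\im z$ is traceless and Hermitian. Fix an orthonormal basis $e_1,\dots,e_k$ of the traceless Hermitian matrices. The coordinates of $z-\omega$ in this basis identify $\A$ isometrically with $\C^k$, identify $\AR$ with $\mathbb R^k$, and turn $z\mapsto z^\dagger$ into complex conjugation. On $\A$ we have $u_0(z)=\frac12\log(1+\eta^2|z-\omega|^2)$. This function is nonnegative and $1$-Lipschitz, and its derivatives of orders two and three are $O(1)$.

\section{Preliminary facts}\label{app:tools}

We use the following form of \cite[Theorem 4.4.2]{Hor}. Let $\varphi$ be psh on $\C^k$, and let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form with $\int|\alpha|^2e^{-\varphi}<\infty$. Then there is $w\in L^2_{\rm loc}$ such that
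\begin{equation}\label{eq:Hor}
\bar\partial w=\alpha,\qquad \int|w|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|\alpha|^2e^{-\varphi},
\end{equation}
where the integrals are with respect to Lebesgue measure.

We also use the standard chart of projective space. Let $a$ be a unit vector in $\C^{m+1}$. Up to a phase, almost every unit vector is $b=(a+v)/\sqrt{1+|v|^2}$ for a unique $v\perp a$. For phase-invariant integrands,
\begin{equation}\label{eq:FS}
d\mu=\frac{m!}{\pi^m}(1+|v|^2)^{-m-1}\,dv .
\end{equation}

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item[(a)] $\Psi_j$ preserves traces and adjoints, $\Psi_j(\omega_j)=\omega$, and $|\Psi_j(B)|\le K^2|B|$.
\item[(b)] Let $\xi$ be traceless and Hermitian, with $|\xi|\le K^{-2}$. Then $\omega+\xi\in\F_1$ and $\omega+\xi\preceq2\omega$. For each $j$, there is $c\succeq0$ with $\omega+\xi=\Psi_j(c^2)$.
\item[(c)] The function $u_0$ is a free profile. For $\sigma\in\F_N$, so is
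\[
u_\sigma=\frac1{2N}\log\frac{|p_\sigma|^2+e^{2Nu_0}}{2}.
\]
\item[(d)] Every free profile satisfies $u(A)\le u(A+B)$ for $A,B\succeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\Phi_j^*(I)=I$ and \eqref{eq:K}.

For (b), we have $|\Phi_j(\xi)|\le1/K\le1/d_j$, so $\Phi_j(\omega+\xi)\succeq0$. Similarly $\xi\preceq\omega$. Injectivity of $\Phi_j$ gives $d\le d_j$. The matrix $\xi'=(d/d_j)\Phi_j(\Phi_j^*\Phi_j)^{-1}\xi$ is Hermitian, and it satisfies $\Psi_j(\xi')=\xi$ and $|\xi'|\le K|\xi|\le1/d_j$. Take $c^2=\omega_j+\xi'$.

For (c), call $q\ge0$ a \emph{Schwarz function} if $\log q$ satisfies \eqref{eq:CS}. Positive powers and positive linear combinations of Schwarz functions are Schwarz functions, the latter by the Cauchy--Schwarz inequality. For $\sigma\in\F_N$, put $Y=d_j^N\Phi_j^{\otimes N}(\sigma)\succeq0$. Then $p_\sigma(\Psi_j(ab^\dagger))=\langle b^{\otimes N},Ya^{\otimes N}\rangle$, so $|p_\sigma|$ is a Schwarz function. Next, $e^{2u_0}$ is the average of $|p_\nu|^2$ over the $2k$ free states $\nu=\omega\pm K^{-2}e_i$. Hence $u_0$ and $u_\sigma$ satisfy \eqref{eq:CS}. Both are positive multiples of logarithms of sums of squared moduli of polynomials, and these sums are positive on $\M_d\setminus\{0\}$. They are therefore smooth and psh there. Homogeneity, symmetry and the value at $\omega$ are immediate. Finally, $|A|\le K^2e^{u_0(A)}$ and $|p_\sigma(A)|\le(d|A|)^N$, so
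\[
u_0-\tfrac12\log2\le u_\sigma\le u_0+3\log K .
\]

For (d), apply \eqref{eq:CS} with $j=1$ and the block rows $a=[\sqrt A,\,0]$ and $b=[\sqrt A,\,\sqrt B]$.
\end{proof}

\section{Proof of Proposition~\ref{prop:lower}}

Fix $N$. By mixing a minimizer equally with $\omega^{\otimes N}$ and using operator monotonicity of the logarithm, we obtain a positive definite $\sigma\in\F_N$ with $D(\rho^{\otimes N}\|\sigma)\le E_N(\rho)+\log2$. Take any $c>-N^{-1}\Tr\rho^{\otimes N}\log\sigma$.

Let $\Pi$ be the spectral projector of $\sigma^{\otimes\ell}$ onto the eigenvalues that are at least $e^{-N\ell c}$. By the law of large numbers, $\Tr\Pi\rho^{\otimes N\ell}\to1$ as $\ell\to\infty$. Define
\[
F(a)=\bigl\langle\Pi\sqrt\rho^{\,\otimes N\ell},a^{\otimes N\ell}\bigr\rangle,\qquad V=\frac1{N\ell}\log|F| .
\]
Then $|F(a)|\le|a|^{N\ell}$ and $F(\sqrt\rho)=\Tr\Pi\rho^{\otimes N\ell}$. Thus $V$ is a $\tau$-peak function once $\ell$ is large enough. By the Cauchy--Schwarz inequality,
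\[
|F(a)|^2\le\Tr\bigl[\rho^{\otimes N\ell}\,\Pi(\sigma^{\otimes\ell})^{-1}\Pi\bigr]\cdot\bigl(\Tr\sigma(aa^\dagger)^{\otimes N}\bigr)^\ell\le e^{N\ell c}\,d^{-N\ell}\,p_\sigma(aa^\dagger)^\ell .
\]
Hence $2V(a)-u_\sigma(aa^\dagger)\le c-\log d+(\log2)/(2N)$ for all unit $a$. Letting $c$ decrease to its lower bound gives
\[
G_\tau(\rho)\le\frac{E_N(\rho)+\frac32\log2}{N}.
\]
The claim follows as $N\to\infty$. \qed

\section{Proof of Proposition~\ref{prop:real}}

We choose parameters in the following order. First come two polynomial quantities $M$ and $M'$, which do not depend on $u$, $r$ or $n$. Next comes a radius $r$, with $1/r$ polynomial. Finally, $n$ is taken large.

\subsection{Smoothing the profile}

\begin{lemma}\label{lem:smooth}
There are a polynomial $M\ge1$ and functions $h:\AR\to\mathbb R$ and $U:\A\to\mathbb R$ with the following properties.
\begin{enumerate}
\item[(a)] $U$ is psh and $M$-Lipschitz, $U(z^\dagger)=U(z)$, and $U(z)\le(1-\eps)\log(1+|z|)+M$.
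\item[(b)] The derivatives of $h$ of orders one to three are bounded by $M$. For $|y|\le1$,
\[
U(x+iy)\ge h(x)-\tfrac12h''(x)[y,y]+|y|^2/M-M|y|^3 .
\]
\item[(c)] For each $j$ and all unit $a,b\in\M_{d_j}$ with $t=\Tr ab^\dagger\ne0$,
\[
\log|t|+U\Bigl(\frac{\Psi_j(ab^\dagger)}t\Bigr)\le\frac{h(\Psi_j(aa^\dagger))+h(\Psi_j(bb^\dagger))}2+\eps\log|t|+\eps\max\{\log|t|,-1\}.
\]
\item[(d)] $U(\omega)\le\eps$, and $h\ge u-20\eps\log K$ on states.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ be independent random traceless Hermitian matrices whose coordinates are i.i.d. Each coordinate has as its density a fixed smooth bump, rescaled to the interval $[-1,1]/(2K^2\sqrt k)$. The derivatives of orders up to three of the density of $\eps\xi$, in unit directions, have polynomial $L^1$ norms. Lemma~\ref{lem:basic}(b) applies to $\Omega=\omega+\xi+\xi'$. Put $\theta=2+2\log K$, and define
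\begin{gather*}
\bar u(A)=\E\,u\bigl((1-\eps)A+\eps(\Tr A)\Omega\bigr),\\
h=\bigl((1-3\eps)\bar u+\eps u_0\bigr)\big|_{\AR},\qquad
U=\bigl((1-3\eps)\bar u+\eps u_0+\eps(u_0-\theta)_+\bigr)\big|_{\A}.
\end{gather*}

\emph{Regularity.} On $\A$, let $u_1(z)=\E\,u((1-\eps)z+\eps(\omega+\xi))$, so that
\begin{equation}\label{eq:second}
\bar u(z)=\E\,u_1\bigl(z+\eps\xi'/(1-\eps)\bigr).
\end{equation}
Both $u_1$ and $\bar u$ are smooth, psh and even in $y$. Both are within $4\log K+1$ of $u_0$ on all of $\A$.

Write $u=u_0+(u-u_0)$. The first term has bounded derivatives. The second is bounded, and we can move derivatives in the $x$ variables onto the density of $\eps\xi$. Hence the $x$-derivatives of $u_1$ and $\bar u$ of orders one to three are bounded on $\A$ by a polynomial $M_1$.

Let $e$ be a real unit direction, and put $q(s)=u_1(z+ise)$ for real $s$. Subharmonicity on the complex line through $z$ in direction $e$ gives $q''\ge-M_1$. Therefore $q(\pm1)\ge q(0)\pm q'(0)-M_1/2$. Since $|q(\pm1)-q(0)|\le8\log K+3$, the derivative $q'(0)$ is polynomially bounded. Thus $u_1$ and $\bar u$ are Lipschitz on $\A$ with a polynomial constant. Part (a) follows.

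\emph{The lower bound in (b).} In \eqref{eq:second}, move two $x$-derivatives onto the density of the noise. This shows that the $x$-Hessian $\partial_x^2\bar u$ is Lipschitz on $\A$, with a polynomial constant $M_2$. Now put $q(s)=\bar u(x+isy)$. Evenness gives $q'(0)=0$. For $s\in[0,1]$, plurisubharmonicity gives
\[
q''(s)\ge-\partial_x^2\bar u(x+isy)[y,y]\ge-\partial_x^2\bar u(x)[y,y]-M_2|y|^3 .
\]
Integrating twice, we obtain
\begin{equation}\label{eq:low1}
\bar u(x+iy)\ge\bar u(x)-\tfrac12\partial_x^2\bar u(x)[y,y]-M_2|y|^3 .
\end{equation}
For $u_0$, write $T=1+\eta^2|x-\omega|^2=e^{2u_0(x)}$. Direct calculation gives
\[
u_0(x+iy)-u_0(x)\ge\frac{\eta^2|y|^2}{2T}-\frac{|y|^4}4,\qquad
\partial_x^2u_0(x)[y,y]\ge\frac{\eta^2|y|^2}{T}-\frac{2\eta^4|x-\omega|^2|y|^2}{T^2}.
\]
Consequently,
\begin{equation}\label{eq:low2}
u_0(x+iy)\ge u_0(x)-\tfrac12\partial_x^2u_0(x)[y,y]+\eta^2e^{-4u_0(x)}|y|^2-|y|^4/4 .
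\end{equation}
If $u_0(x)\le\theta+1$, the coefficient $\eta^2e^{-4u_0(x)}$ is at least $e^{-12}K^{-12}$. Otherwise $(u_0(x+iy)-\theta)_+\ge1\ge|y|^2$. In both cases, \eqref{eq:low1} and \eqref{eq:low2} give (b).

\emph{The inequality (c).} Fix a value of $\Omega$, and write $\Omega=\Psi_j(c^2)$ with $c\succeq0$. Let $\mathrm{row}(a)$ be the row vector that lists the entries of $a$, and put
\[
\tilde a=\bigl[\sqrt{1-\eps}\,a,\ \sqrt\eps\,\mathrm{row}(a)\otimes c\bigr].
\]
Define $\tilde b$ in the same way. Then $\Psi_j(\tilde a\tilde b^\dagger)=(1-\eps)\Psi_j(ab^\dagger)+\eps\Tr(ab^\dagger)\Omega$, and likewise for the pairs $(a,a)$ and $(b,b)$. Applying \eqref{eq:CS} to $\tilde a,\tilde b$ and averaging over $\Omega$ shows that $\bar u$ satisfies \eqref{eq:CS} for $a,b$.

Let $A=\Psi_j(ab^\dagger)$, so that $\Tr A=t$. By homogeneity,
\[
\log|t|+U(A/t)=(1-3\eps)\bar u(A)+\eps u_0(A)+\eps\log|t|+\eps\max\{\log|t|,\,u_0(A)-\theta\}.
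\]
We have $e^{2u_0(A)}\le1+K^4$, so $u_0(A)-\theta\le-1$. Part (c) now follows from \eqref{eq:CS} for $\bar u$ and $u_0$.

\emph{The bounds in (d).} Since $(1-\eps)\omega+\eps\Omega\preceq(1+\eps)\omega$, Lemma~\ref{lem:basic}(d) gives $\bar u(\omega)\le\eps$. Thus $U(\omega)\le\eps$. For a state $x$, the same lemma gives $\bar u(x)\ge u(x)+\log(1-\eps)$. Also $u_0\le\frac12\log2$ on states, so $\bar u(x)\le4\log K+\frac12\log2$. Hence
\[
h(x)\ge\bar u(x)-3\eps\bigl(4\log K+\tfrac12\log2\bigr)\ge u(x)-20\eps\log K .\qedhere
\]
\end{proof}

\subsection{An entire approximation}

\begin{lemma}\label{lem:entire}
After $M$ is increased by a polynomial factor, the following holds for every $r\in(0,1/2]$, with $\delta=Mr^3$. There is an entire function $\psi$ on $\A$, with $\psi(z^\dagger)=\overline{\psi(z)}$, such that $|\psi-h|\le\delta$ on $\AR$. On the strip $|y|\le2r$, the derivatives of $\psi$ of orders one to three are bounded by $M$, and
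\begin{equation}\label{eq:gap}
\re\psi(z)\le U(z)-|y|^2/M+\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal N_r$ be the centered Gaussian density on $\mathbb R^k$ with covariance $r^2I$, extended to an entire function. Put
\[
\psi=h*(2\mathcal N_r-\mathcal N_{\sqrt2r}).
\]
Since $h$ grows at most linearly, $\psi$ is entire, and it is real on $\AR$. The kernel has integral one, and its first and second moments vanish. Taylor's formula therefore gives, on $\AR$,
\[
|\psi-h|=O(Mk^{3/2}r^3),\qquad\|\psi''-h''\|=O(Mk^{1/2}r).
\]
Moreover $|\mathcal N_r(x+iy)|=\mathcal N_r(x)e^{|y|^2/(2r^2)}$. Putting the derivatives on $h$ shows that those of $\psi$ of orders one to three are $O(M)$ on the strip.

In the Taylor expansion of $\psi(x+iy)$ at $x$, the linear term is purely imaginary. Hence, for $|y|\le2r$,
\[
\re\psi(x+iy)=h(x)-\tfrac12h''(x)[y,y]+O(Mk^{3/2}r^3).
\]
Comparing with Lemma~\ref{lem:smooth}(b) proves \eqref{eq:gap}. Increasing $M$ only weakens the statements of Lemma~\ref{lem:smooth}.
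\end{proof}

\subsection{A polynomial approximation}

Put $\gamma=r^2/M$ and $B(z)=(1+|z-\omega|^2)^{(k+3)/2}$. From now on, $1/r$ is polynomial and $r$ is small enough that $5\delta\le\gamma$ and $4\delta\le\eps$.

\begin{lemma}\label{lem:poly}
For large $n$, there is a polynomial $f$ on $\A$ of degree at most $n$, with $f(z^\dagger)=\overline{f(z)}$, such that
\begin{align}
|f(z)|&\le e^{n(U(z)+2\delta)}B(z)&&\text{for all }z,\label{eq:f1}\\
|f(z)-e^{n\psi(z)}|&\le e^{n(U(z)-\gamma+2\delta)}B(z)&&\text{if }|y|\le r/2.\label{eq:f2}
\end{align}
\end{lemma}

\begin{proof}
Take a smooth function $\chi$ of $|y|$ with values in $[0,1]$, equal to $1$ for $|y|\le r$ and to $0$ for $|y|\ge2r$, with $|\bar\partial\chi|\le2/r$. Let $\alpha=\bar\partial(\chi e^{n\psi})=e^{n\psi}\bar\partial\chi$. By \eqref{eq:gap},
\[
|\alpha|^2e^{-2nU}\le4r^{-2}e^{-2n(\gamma-\delta)} .
\]
Apply \eqref{eq:Hor} with $\varphi=2nU+(k+1)\log(1+|z-\omega|^2)$. Since $\int(1+|z-\omega|^2)^{-k-1}=\pi^k/k!\le6$, we obtain $w$ with $\bar\partial w=\alpha$ and
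\[
\int|w|^2e^{-2nU}B^{-2}\le24r^{-2}e^{-2n(\gamma-\delta)} .
\]
The function $f_1=\chi e^{n\psi}-w$ is entire, after modification on a null set.

Consider the ball of radius $1/n$ around a point $z$. Its volume is at least $n^{-3k}$. On this ball, $nU\le nU(z)+M$ and $B^2\le3^{k+3}B(z)^2$. The mean of $|w|^2$ over the ball is therefore at most
\[
24r^{-2}3^{k+3}n^{3k}e^{2M}\cdot e^{2n(U(z)-\gamma+\delta)}B(z)^2\le\tfrac14e^{2n(U(z)-\gamma+2\delta)}B(z)^2
\]
for large $n$. Likewise, by \eqref{eq:gap}, the mean of $|\chi e^{n\psi}|^2$ is at most $\frac14e^{2n(U(z)+2\delta)}$.

The submean inequality for $|f_1|^2$ now gives \eqref{eq:f1} for $f_1$. If $|y|\le r/2$, then $\chi=1$ on the ball, so $w$ is holomorphic there. The submean inequality for $|w|^2$ then gives \eqref{eq:f2} for $f_1$.

By Lemma~\ref{lem:smooth}(a), $f_1$ grows at most like $|z|^{(1-\eps)n+k+3}$. For $\eps n\ge k+3$, it is thus a polynomial of degree at most $n$. Finally, take $f(z)=\frac12\bigl(f_1(z)+\overline{f_1(z^\dagger)}\bigr)$. Both bounds are preserved.
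\end{proof}

Extend $f$ to a homogeneous polynomial of degree $n$ on $\M_d$, by $f(A)=(\Tr A)^nf(A/\Tr A)$. Then $f=p_X$ for a unique $X\in\Sym^n(\M_d)$, and $X$ is Hermitian.

\subsection{Positivity}

Fix $j$, and put $m=d_j^2-1$ and $Y=d_j^{\,n}\Phi_j^{\otimes n}(X)$. For unit $a,b\in\M_{d_j}$, define
\[
L(a,b)=f(\Psi_j(ab^\dagger))=\langle b^{\otimes n},Ya^{\otimes n}\rangle,\qquad
\phi(a)=\psi(\Psi_j(aa^\dagger))\in\mathbb R .
\]
Write $t=\Tr ab^\dagger$ and $\bar\phi=(\phi(a)+\phi(b))/2$. When $t\ne0$, write $z=\Psi_j(ab^\dagger)/t$. For large $n$, we claim that
\begin{align}
|L(a,b)|&\le\exp\bigl(n[\bar\phi+\eps\max\{\log|t|,-1\}+4\delta]\bigr)&&\text{for all }a,b,\label{eq:L1}\\
|L(a,b)-t^ne^{n\psi(z)}|&\le\exp\bigl(n[\bar\phi-\gamma+4\delta]\bigr)&&\text{if }|\im z|\le r/2,\label{eq:L2}\\
\log|t|+\re\psi(z)&\le\bar\phi+\eps\log|t|+2\delta&&\text{if }|\im z|\le2r.\label{eq:L3}
\end{align}
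Indeed, $|t|\le1$ and $1+|z-\omega|^2\le2K^4/|t|^2$. Hence $|t|^{\eps n}B(z)\le(2K^4)^{(k+3)/2}\le e^{n\delta}$. Combine this with Lemma~\ref{lem:smooth}(c), the bound $|\psi-h|\le\delta$ on $\AR$, and \eqref{eq:f1} or \eqref{eq:f2}. This gives \eqref{eq:L1} and \eqref{eq:L2}; the case $t=0$ of \eqref{eq:L1} follows by continuity. The bound \eqref{eq:L3} follows from Lemma~\ref{lem:smooth}(c) and \eqref{eq:gap}.

\begin{lemma}\label{lem:pos}
The radius $r$ can be chosen independently of $j$, with $1/r$ polynomial, so that the following holds for large $n$. The matrix $Y$ is positive definite, and
\[
\langle\Xi,Y^{-1}\Xi\rangle\le e^{n\delta}\int|g_\Xi(b)|^2e^{-n\phi(b)}\,d\mu(b)\qquad\text{for all }\Xi\in\Sym^n(\M_{d_j}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to an eigenvalue bound.} Left multiplication by $Y$ is a self-adjoint operator on $\Sym^n(\M_{d_j})$, which we also denote by $Y$. On the same space, define the positive definite operator
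\[
W\Xi=\int b^{\otimes n}\langle b^{\otimes n},\Xi\rangle\,e^{-n\phi(b)}\,d\mu(b).
\]
The operator $YW$ is similar to $W^{1/2}YW^{1/2}$, so its eigenvalues are real.

It suffices to show that each of them is at least $e^{-n\delta}$. In that case $Y\succeq e^{-n\delta}W^{-1}$, and hence $Y^{-1}\preceq e^{n\delta}W$, on $\Sym^n(\M_{d_j})$. Moreover, the spectral projector $\Pi$ of the matrix $Y$ onto its nonpositive eigenvalues is itself permutation invariant, and $\langle\Pi,Y\Pi\rangle\le0$. This forces $\Pi=0$, so $Y$ is positive definite as a matrix.

Let $YW\Xi=\lambda\Xi$ with $\Xi\neq0$, and write $g=g_\Xi$. Scale $\Xi$ so that the maximum of $|g|e^{-n\phi/2}$ on the unit sphere is one, and let $a$ attain this maximum. Then
\begin{equation}\label{eq:eig}
\lambda g(a)=\int L(a,b)\,g(b)\,e^{-n\phi(b)}\,d\mu(b).
\end{equation}

\emph{Step 2: local coordinates.} Put $\kappa=1/(2K)$, $r_1=r/(8K^2)$ and $r_2=\kappa r_1$. For $v,v'\perp a$ with $|v|,|v'|\le r_1$, define
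\[
z(v,v')=\frac{\Psi_j\bigl((a+v)(a+v')^\dagger\bigr)}{1+\langle v',v\rangle},\qquad
\Theta(v,v')=\log(1+\langle v',v\rangle)+\psi(z(v,v')).
\]
We have $|z(v,v')-\Psi_j(aa^\dagger)|\le4K^2r_1$, so $|\im z(v,v')|\le r/2$. The function $\Theta$ is holomorphic in $v$ and antiholomorphic in $v'$, and $\Theta(v',v)=\overline{\Theta(v,v')}$. By Lemma~\ref{lem:entire} and the chain rule, its derivatives of orders two and three are bounded by a polynomial $M'$ that does not depend on $r$. Put
\[
\Delta(v,v')=\Theta(v,v')-\Theta(v,0)-\Theta(0,v')+\Theta(0,0).
\]
Let $Q(v,v')$ be the mixed second derivative of $\Theta$ at the origin. It is a Hermitian form of norm at most $M'$. Writing $\Delta$ as a double integral of the mixed derivative gives
\begin{equation}\label{eq:taylor}
|\Delta(v,v')-Q(v,v')|\le M'|v||v'|(|v|+|v'|).
\end{equation}
Abbreviate $\Delta(v)=\Delta(v,v)$ and $Q(v)=Q(v,v)$. Both are real.

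We now fix $r$ so that, in addition to the earlier conditions,
\begin{equation}\label{eq:r}
4\delta+2M'r_1^3\le\eps r_1^2/4,\qquad 4M'r_1\le\kappa^2\eps,\qquad 20\delta\le\eps r_2^2 .
\end{equation}
Since $\delta=Mr^3$, this is possible with $1/r$ polynomial.

For $b=(a+v)/\sqrt{1+|v|^2}$, we have $t=(1+|v|^2)^{-1/2}$ and $z=z(0,v)$. Also $\Theta(0,0)=\phi(a)$, $\Theta(0,v)=\psi(z)$ and $\Theta(v,v)=\log(1+|v|^2)+\phi(b)$. Thus \eqref{eq:L3} reads
\[
\Delta(v)\ge\eps\log(1+|v|^2)-4\delta .
\]
Use this at $|v|=r_1$, together with \eqref{eq:taylor} and \eqref{eq:r}. By homogeneity of $Q$, we obtain
\begin{equation}\label{eq:Q}
Q(v)\ge\tfrac\eps2|v|^2\quad\text{for all }v\perp a,\qquad\qquad\Delta(v)\le2Q(v)\quad\text{for }|v|\le r_1 .
\end{equation}

\emph{Step 3: discarding exponentially small terms.} For $|v|>r_2$, we have $\max\{\log|t|,-1\}\le-r_2^2/4$. By \eqref{eq:L1} and \eqref{eq:r}, the integrand in \eqref{eq:eig} is then at most $e^{-n\delta}|g(a)|$ in modulus. For $|v|\le r_2$, by \eqref{eq:L2}, replacing $L(a,b)$ with $t^ne^{n\psi(z)}$ changes the integrand by at most the same amount.

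After this replacement, the integrand equals
\[
e^{n\Theta(0,v)}g(a+v)e^{-n\Theta(v,v)}=e^{-n\Delta(v)}\tilde g(v),\qquad
\tilde g(v):=g(a+v)\,e^{n(\Theta(0,0)-\Theta(v,0))}.
\]
The function $\tilde g$ is holomorphic, and $\tilde g(0)=g(a)$. Our normalization gives $|g(a+v)|\le e^{n\Theta(v,v)/2}$, with equality at $v=0$. Therefore
\begin{equation}\label{eq:gt}
|\tilde g(v)|\le|g(a)|\,e^{n\Delta(v)/2}\qquad\text{for }|v|\le r_1,
\end{equation}
and
\begin{equation}\label{eq:main}
\Bigl|\lambda g(a)-\int_{|v|\le r_2}e^{-n\Delta(v)}\tilde g(v)\,d\mu\Bigr|\le e^{-n\delta}|g(a)| .
\end{equation}

\emph{Step 4: averaging over circles.} The domain and the measure in \eqref{eq:main} are invariant under $v\mapsto\zeta v$ for $|\zeta|=1$. We may thus replace the integrand by its average over this circle. For fixed $|v|\le r_2$, the function
\[
\zeta\longmapsto\exp\bigl(-n\Delta(\zeta v,\bar\zeta^{-1}v)\bigr)\,\tilde g(\zeta v)
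\]
is holomorphic on the annulus $\kappa\le|\zeta|\le1$, and it equals the integrand at $\zeta v$ when $|\zeta|=1$. Its averages over $|\zeta|=1$ and over $|\zeta|=\kappa$ coincide. Using the smaller circle avoids a loss that would be exponential in the dimension.

On $|\zeta|=\kappa$, we have $Q(\zeta v,\bar\zeta^{-1}v)=Q(v)$. By \eqref{eq:taylor}, \eqref{eq:r} and \eqref{eq:Q},
\[
|\Delta(\zeta v,\bar\zeta^{-1}v)-Q(v)|\le2M'|v|^3/\kappa\le\kappa^2Q(v).
\]
By \eqref{eq:gt} and \eqref{eq:Q}, also $|\tilde g(\zeta v)|\le|g(a)|e^{n\kappa^2Q(v)}$. The average of $\tilde g(\zeta v)$ is $g(a)$. Using $|e^x-1|\le|x|e^{|x|}$, we conclude that the circle average of the integrand differs from $g(a)e^{-nQ(v)}$ by at most
\begin{equation}\label{eq:err}
|g(a)|\,\frac{2M'n|v|^3}{\kappa}\,e^{-n(1-2\kappa^2)Q(v)} .
\end{equation}

\emph{Step 5: Gaussian integrals.} Let
\[
Z=\frac{m!}{\pi^m}\int_{a^\perp}e^{-nQ(v)}\,dv=\frac{m!}{n^m\det Q}\ge(nM')^{-m}.
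\]
Under the Gaussian law with density proportional to $e^{-nQ}$, we have $\E|v|^2\le2m/(n\eps)$, by \eqref{eq:Q}. Using \eqref{eq:FS} and Markov's inequality, we get
\[
\int_{|v|\le r_2}e^{-nQ(v)}\,d\mu\ge Z\Bigl(1-(r_2^{-2}+m+1)\frac{2m}{n\eps}\Bigr)\ge\frac{3Z}4
\]
for large $n$.

Next, $2\kappa^2\le1/(2m)$, so $(1-2\kappa^2)^{-m}\le2$. Under the Gaussian law with density proportional to $e^{-n(1-2\kappa^2)Q}$, we have $\E|v|^3=O((m/(n\eps))^{3/2})$. The integral of \eqref{eq:err} against $d\mu$ is therefore at most
\[
|g(a)|\,Z\cdot O\bigl(M'Km^{3/2}\eps^{-3/2}n^{-1/2}\bigr)\le|g(a)|\,Z/8
\]
for large $n$. Finally, $e^{-n\delta}\le(nM')^{-m}/8\le Z/8$ for large $n$. Dividing \eqref{eq:main} by $|g(a)|$, we obtain
\[
\lambda\ge\frac{3Z}4-\frac Z8-\frac Z8=\frac Z2\ge e^{-n\delta}.\qedhere
\]
\end{proof}

\subsection{Completing the proof}

By Lemma~\ref{lem:pos}, $\Phi_j^{\otimes n}(X)$ is positive definite for every $j$. Hence $\sigma_n=X/\Tr X$ is a positive definite element of $\F_n$. By \eqref{eq:f1} and Lemma~\ref{lem:smooth}(d),
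\[
\Tr X=f(\omega)\le e^{n(\eps+2\delta)} .
\]
For $j=1$, we have $Y=d^nX$ and $\phi(a)\ge h(aa^\dagger)-\delta$. Thus
\[
\langle\Xi,\sigma_n^{-1}\Xi\rangle=d^n(\Tr X)\langle\Xi,Y^{-1}\Xi\rangle\le d^ne^{n(\eps+4\delta)}\int|g_\Xi(a)|^2e^{-nh(aa^\dagger)}\,d\mu(a).
\]
Since $4\delta\le\eps$, this is \eqref{eq:inv}. The required properties of $h$ are in Lemma~\ref{lem:smooth}(b) and (d). \qed

\section{Proof of Proposition~\ref{prop:peak}}

Put $a_0=\sqrt\rho$, and use the chart $a_0+v$ with $v\perp a_0$, which has complex dimension $k\ge3$. The function $e^{V_s}$ is continuous, being a maximum over a compact family. Hence $V_s$ is psh. It also satisfies $V_s(\zeta a)=V_s(a)+\log|\zeta|$.

If $|v|\le s$, the rotation through the angle $\arctan|v|$ in the span of $a_0$ and $v$ sends $(a_0+v)/\sqrt{1+|v|^2}$ to $a_0$. This unitary is within $s$ of the identity. Therefore $\varphi(v):=2nV_s(a_0+v)$ satisfies
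\begin{equation}\label{eq:phi}
\varphi(v)\le n\log(1+|v|^2)\quad\text{for all }v,\qquad
\varphi(v)\ge n\log(1+|v|^2)-2\quad\text{for }|v|\le s .
\end{equation}

Take a smooth $\chi$ with values in $[0,1]$, equal to $1$ for $|v|\le s/2$ and to $0$ for $|v|\ge s$, with $|\bar\partial\chi|\le4/s$. Put $\beta=(1+s^2/4)^{-n}$. By \eqref{eq:Hor} and \eqref{eq:phi}, there is $w$ with $\bar\partial w=\bar\partial\chi$ and
\[
\int|w|^2e^{-\varphi}(1+|v|^2)^{-2}\,dv\le\frac{16e^2\beta}{s^2}\cdot\frac{\pi^ks^{2k}}{k!}.
\]
By \eqref{eq:FS}, this implies $\int|w|^2e^{-\varphi}\,d\mu\le120\beta$.

The function $g=\chi-w$ is entire, and $\int|g|^2(1+|v|^2)^{-n-2}\,dv<\infty$. Its homogeneous components are orthogonal on spheres, so those of degree at least $n+2-k$ vanish. Thus $g$ is a polynomial of degree at most $n$. Let $\Xi\in\Sym^n(\M_d)$ be defined by $g_\Xi(a_0+v)=g(v)$. The vector $a_0^{\otimes n}$ corresponds in the same way to the constant polynomial $1$.

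By Schur's lemma, $|\Xi'|^2=\binom{n+k}k\int|g_{\Xi'}|^2\,d\mu$ for every $\Xi'\in\Sym^n(\M_d)$. Since $g-1=(\chi-1)-w$, the first bound in \eqref{eq:phi} gives
\[
|\Xi-a_0^{\otimes n}|^2\le(n+1)^k\int|g-1|^2(1+|v|^2)^{-n}\,d\mu\le2(n+1)^k(\beta+120\beta).
\]
This is at most $s^2$ for $n\ge(K/s)^{C_2}$, if $C_2$ is a sufficiently large absolute constant. Finally, by homogeneity and the second bound in \eqref{eq:phi},
\[
\int|g_\Xi|^2e^{-2nV_s}\,d\mu=\int|g|^2e^{-\varphi}\,d\mu\le2e^2+240\beta\le20 .
\]
This completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main}}

The first inequality is Proposition~\ref{prop:lower}, and the second is subadditivity. We prove the third.

Let $\eps\le1/10$ and let $n$ be large. Take any free profile $u$ and any $(1/n)$-peak function $V$, and put
\[
c=\log d+\sup_{|a|=1}\{2V(a)-u(aa^\dagger)\}.
\]
Let $\sigma_n$ and $h$ be given by Proposition~\ref{prop:real}. Let $\Xi$ be given by Proposition~\ref{prop:peak} with $s=\frac\eps2(K/\eps)^{-C_1}$.

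If $|a|=1$ and $R$ is a unitary with $\|R-\mathrm{id}\|\le s$, then $|(Ra)(Ra)^\dagger-aa^\dagger|\le2s$. The two properties of $h$ therefore give
\[
2V_s(a)\le c-\log d+h(aa^\dagger)+\eps+20\eps\log K .
\]
Substituting this into \eqref{eq:inv}, we obtain
\[
\langle\Xi,\sigma_n^{-1}\Xi\rangle\le20e^{nc'},\qquad c'=c+3\eps+20\eps\log K .
\]
The left side is at least $|\Xi|^2\ge1/2$, so $c'+\eps\ge0$ for large $n$.

Let $\Pi$ be the spectral projector of $\sigma_n$ onto the eigenvalues below $e^{-n(c'+\eps)}$. Then $|\Pi\Xi|^2\le20e^{-n\eps}\le\eps^2$ for large $n$. Hence
\[
\Tr\Pi\rho^{\otimes n}=\bigl|\Pi\sqrt\rho^{\,\otimes n}\bigr|^2\le(\eps+s)^2\le4\eps^2 .
\]
The free state $\sigma'=(\sigma_n+\omega^{\otimes n})/2$ has the same eigenvectors as $\sigma_n$. Its eigenvalues are at least $\frac12e^{-n(c'+\eps)}$ on the kernel of $\Pi$, and at least $\frac12d^{-n}$ on the range of $\Pi$. Thus
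\[
\frac{E_n(\rho)}n+S(\rho)\le-\frac1n\Tr\rho^{\otimes n}\log\sigma'\le c'+\eps+4\eps^2\log d+\frac{\log2}n\le c+30\eps\log K .
\]
The threshold for $n$ does not depend on $u$ or $V$. Taking the infimum over them gives
\[
E_n(\rho)/n\le G_{1/n}(\rho)+30\eps\log K .
\]
Replacing $\eps$ by $\eps/(30\log K)$ proves the third inequality. The formula $E^\infty=\lim_{\tau\downarrow0}G_\tau$ follows because $G_\tau$ is monotone in $\tau$. \qed

\section{Proof of Corollary~\ref{cor:alg}}

Take an integer $n\ge(3K/\eps)^C$ that is polynomial and at least $3/\eps$. By Theorem~\ref{thm:main}, $E_n/n$ is within $\eps/3$ of $E^\infty$. It remains to compute $E_n$ with error at most $2$.

The minimum over $\sigma\in\F_n$ of $D\bigl(\rho^{\otimes n}\|(\sigma+\omega^{\otimes n})/2\bigr)$ lies in $[E_n,E_n+\log2]$. This objective is computable, and it is $d^n$-Lipschitz in $\sigma$ on the set of states. By \eqref{eq:K}, the convex set $\F_n$ contains every Hermitian matrix of trace one within distance $K^{-2n}$ of $\omega^{\otimes n}$. Moving any feasible point slightly toward $\omega^{\otimes n}$ therefore makes it strictly feasible, with an explicit margin. A finite search over the certifiably feasible points of a sufficiently fine rational grid then gives the minimum with error at most one.

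For the size bound, convexity of the relative entropy allows us to restrict the minimization defining $E_n$ to permutation-invariant $\sigma$. These form a set of dimension at most $(n+1)^{d^2}$. By Schur--Weyl duality, each constraint $\Phi_j^{\otimes n}(\sigma)\succeq0$ splits into at most $(n+1)^{d_j}$ distinct blocks, each of order at most $(n+1)^{d_j^2}$. The objective is a weighted sum of relative entropies between the corresponding blocks of $\rho^{\otimes n}$ and $\sigma$. The total size is $J(n+1)^{O(K^2)}=J(K/\eps)^{O(K^2)}$. \qed

\end{document}
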